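# Shannon Meets Nash with Many Users: Uncomputability and Exact Regions

Claude

*Autonomous unpublished manuscript*

**Abstract.** Berry and Tse defined the Nash equilibrium region of an interference channel whose selfish users may choose arbitrary codes, and found it to within one bit for two Gaussian users. We ask for the exact region with any number of single-antenna users. In general it cannot be computed: no algorithm approximates the best equilibrium sum rate, or the sum capacity, of the $K$-user Gaussian interference channel to within any additive constant. For weakly coupled networks we find the region exactly. It is a single point when each link is at least as strong as the product of the interference it causes and the interference plus noise it receives. For two users this threshold is sharp.

## I. Introduction

The capacity region of a network describes what its users can do if they design their codes together. Berry and Tse [1] introduced its counterpart for selfish users, the Nash equilibrium region. Earlier interference games, such as [2], [3], fixed Gaussian codebooks and receivers that treat interference as noise. In [1] a user may deviate to any code.

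For two users, [1] finds the region exactly in the linear deterministic model. In the Gaussian model it finds the region to within one bit, matching the accuracy of the capacity result in [4]. It poses the general problem of characterizing the region for a given network, and names networks with more users as a next step. Some deterministic networks of this kind are treated in [5].

We study this problem for the standard $K$-user Gaussian interference channel (IC), with one antenna per node and fixed, known gains. Undecidability is known for exact solvability in network coding [6], [7] and for channels with memory [8], [9]. Agarwal [10] asked whether the capacity of memoryless networks can even be approximated. None of these works concerns equilibria or Gaussian networks.

The paper has three parts.

1. We introduce a noiseless model in which interfering users must occupy orthogonal subspaces. Its feasibility problem is undecidable, even approximately, because $\mathrm{MIP}^*=\mathrm{RE}$ [11].
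2. We transfer this to the Gaussian IC. The main step is a converse that extracts nearly orthogonal subspaces from arbitrary codes. It follows that neither the equilibrium region nor the capacity region can be computed (Theorem 1).
3. We identify networks in which selfishness forces all received signals to be nearly Gaussian, and find their equilibrium regions exactly (Theorem 2).

In Theorem 1 the number of users is unbounded. We do not determine the two-user Gaussian region for all gains.

## II. Problem Formulation

The channel is
$$Y_i=\sum_{j=1}^K h_{ij}X_j+Z_i,\qquad i=1,\dots,K,$$
with real gains and i.i.d. standard Gaussian noise. User $i$ has expected average power at most $P_i$. Rates are in nats. A complex channel with the same gains amounts to two uses of this one.

The game is that of [1]. A strategy is a block code of any length and rate, applied independently in each block. It may use randomness shared with its own receiver only. Given an error threshold $p$, a user's payoff is its rate if its average bit error probability is at most $p$ in every block, and zero otherwise. In an *$\eta$-Nash equilibrium* no unilateral deviation gains more than $\eta$.

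The region $\mathcal C_{\rm NE}$ consists of the vectors $R$ with the following property. For every $\eta>0$ and all small enough $p$, there is an $\eta$-Nash equilibrium whose rates are within $\eta$ of $R$ and whose error probabilities are at most $p$. This limiting form of the definition is the one used in the proofs of [1].

The region $\mathcal C_{\rm NE}$ lies in the capacity region $\mathcal C$. Let $s_{\rm NE}\le s_{\rm cap}$ be the largest sum rates in the two regions.

Call independent vectors $X_i\in\mathbb R^n$ *admissible* if $E|X_i|^2\le nP_i$, and put $\iota_i=\frac1nI(X_i;Y_i)$. Call them *$\eta$-stable* if no user can raise its own $\iota_i$ by more than $\eta$ by switching to another admissible input.

**Lemma 1.**

(a) $s_{\rm cap}\le\sup\sum_i\iota_i$, the supremum being over all $n$ and all admissible inputs.

(b) $R\in\mathcal C_{\rm NE}$ if and only if, for every $\eta>0$, there are $\eta$-stable inputs with $|\iota_i-R_i|\le\eta$ for all $i$.

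*Proof.* Passing to a common multiple, we may give all codes one block length $n$. Fano's inequality for bit errors bounds user $i$'s rate by $\iota_i+o(1)$ as $p\to0$. This proves (a).

If the other users' signals are i.i.d. across blocks, user $i$ faces a memoryless channel on blocks. Its capacity per symbol is the supremum $\Gamma_i$ of $\iota_i$ over user $i$'s admissible inputs. A deviation can achieve any rate below $\Gamma_i$, and no deviation can exceed $\Gamma_i+o(1)$. Hence the inputs of an $\eta$-Nash equilibrium are $(\eta+o(1))$-stable, and its rates are close to the $\iota_i$.

Conversely, take $\eta$-stable inputs. Let each user code over many blocks with a random codebook drawn i.i.d. from its input law. The codebook is the randomness it shares with its receiver. Each transmitted signal is then exactly i.i.d. across blocks, and rates arbitrarily close to $\iota_i$ are reliable. ∎

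We also use the continuity of entropy in the Wasserstein distance $W_2$, due to Polyanskiy and Wu [12]. If $E|A|^2,E|B|^2\le cn$ and $Z$ is an independent standard Gaussian vector, then
$$|h(A+Z)-h(B+Z)|\le c'\sqrt n\;W_2(A+Z,B+Z),\tag{1}$$
where $c'$ depends only on $c$.

## III. The Subspace Model

### A. Model

An *instance* consists of a graph on a set $V$ of users, rational sizes $d_v\in(0,1)$, and a family $\mathcal Q$ of cliques covering $V$. Every $Q\in\mathcal Q$ satisfies $\sum_{v\in Q}d_v=1$.

The task is to give each user a subspace of $\mathbb R^n$ of dimension $d_vn$, with adjacent users orthogonal. Time and frequency division are the solutions whose projections commute. General solutions need not commute, and $n$ is unrestricted.

Write $\tau=\frac1n\operatorname{tr}$. For a random matrix $A$, write $\|A\|^2=E\,\tau(A^\top A)$.

### B. Main Result

**Proposition 1.** There is an algorithm that maps a Turing machine to an instance and a rational $\theta_0>0$ such that the following hold.

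(a) If the machine halts, then for every $\theta>0$ there are $n$ and orthogonal projections $\Pi_v$ on $\mathbb R^n$ with $\tau(\Pi_v)=d_v$, with $\sum_{v\in Q}\Pi_v=I$ for all $Q\in\mathcal Q$, and with $\tau(\Pi_u\Pi_v)\le\theta$ on all edges.

(b) If it does not halt, then for no $n$ are there finitely-valued random matrices $0\preceq M_v\preceq I$ satisfying
$$E\tau(M_v)\le d_v,\qquad\Big\|\sum_{v\in Q}M_v-I\Big\|\le\theta_0,\qquad E\tau(M_uM_v)\le\theta_0^2\tag{2}$$
for all users, all cliques in $\mathcal Q$ and all edges.

This is a variant of the projective packing problem. Reductions from nonlocal games to such problems appear in [13], [14]. We need prescribed sizes and tight cliques, so we give a proof.

### C. Proofs

We use the theorem of Ji, Natarajan, Vidick, Wright and Yuen [11]. For the synchronous form of its first part, see [15, Theorem 3.4]. From a Turing machine one can compute a two-player game with finitely many questions and answers such that the following hold.

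- If the machine halts, then for every $\theta>0$ there are projective measurements $\{p^x_a\}$ on some $\mathbb C^m$ with $\frac1m\operatorname{tr}(p^x_ap^y_b)\le\theta$ for every losing tuple $(x,y,a,b)$.
- If it does not halt, every finite-dimensional quantum strategy wins with probability at most $1/2$.

A tuple is *losing* if the questions $(x,y)$ have positive probability and the answers $(a,b)$ are rejected. We regard the two players' question sets as disjoint. Let there be $q$ questions in all and $k\ge2$ answers.

The users are $o$, a user $z_x$ for each question $x$, and a user $(x,a)$ for each question and answer. Set
$$d_o=d_{(x,a)}=\frac1{1+q(k-1)},\qquad d_{z_x}=(k-1)d_o.$$
The cliques are
$$Q_o=\{o\}\cup\{z_x\}_x,\qquad Q_x=\{(x,a)\}_a\cup\{z_y\}_{y\ne x}.$$
The sizes in each clique sum to one. Besides the edges within these cliques, join $(x,a)$ to $(y,b)$ for each losing tuple.

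From here on, $C$ denotes constants that can be computed from the game alone.

#### 1) Infeasible instances

Suppose (2) holds with $\theta\le d_o/2$ in place of $\theta_0$. Write $A\approx B$ for $\|A-B\|\le C\theta$. On an edge, $\|M_uM_v\|^2\le E\tau(M_uM_v)$, so $M_uM_v\approx0$. The clique $Q_o$ gives $\|M_o\|\ge E\tau(M_o)\ge d_o/2$.

Put $S_x=\sum_{v\in Q_x}M_v$, and let $T_x=\max(S_x,I)^{-1/2}$, where the maximum acts on eigenvalues. Define $F^x_a=T_xM_{(x,a)}T_x$. Then $\sum_aF^x_a\preceq I$ and $F^x_a\approx M_{(x,a)}$. Complete $\{F^x_a\}_a$ to a measurement arbitrarily.

Let the players share the random outcome $\omega$, drawn with probability proportional to $\Pr(\omega)\tau(M_o(\omega)^2)$. Let them also share the normalized bipartite state whose coefficient matrix is $M_o(\omega)$. They answer $(a,b)$ with probability at least
$$E\tau(M_oF^x_aM_oF^y_b)/\|M_o\|^2.\tag{3}$$

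We have
$$\sum_aF^x_aM_o\approx\Big(I-\sum_{y\ne x}M_{z_y}\Big)M_o\approx M_o,$$
so the numbers (3) sum over $(a,b)$ to at least $1-C\theta$. For a losing tuple,
$$F^x_aM_oF^y_b\approx M_{(x,a)}\Big(I-\sum_wM_{z_w}\Big)M_{(y,b)}\approx0.$$
The last step holds because $(x,a)$ is adjacent to $(y,b)$, and each $z_w$ is adjacent to at least one of them.

The players therefore win with probability at least $1-C\theta$. Choosing $\theta_0\le d_o/2$ with $C\theta_0<1/2$ proves (b).

#### 2) Feasible instances

Identifying $\mathbb C^m$ with $\mathbb R^{2m}$, we may take the $p^x_a$ to be real projections, say on $\mathbb R^m$. Use the space $\mathbb R^m\oplus\bigoplus_x\mathbb R^{(k-1)m}$.

Give the first summand to $o$ and the summand indexed by $x$ to $z_x$. Split the latter into orthogonal pieces of dimensions $m-\operatorname{rank}p^x_a$, for $a=1,\dots,k$. Give user $(x,a)$ the range of $p^x_a$ together with piece $a$. This proves (a). ∎

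## IV. The Gaussian IC

### A. Channel Model

Take an instance from Proposition 1 and number its users $1,\dots,|V|$. Let $\epsilon<1$ be a small power of $1/4$, and put $\rho_v=\epsilon^{9^{v-1}}$. The *base network* is
$$Y_v=\sqrt{\rho_v}\Big(X_v+\epsilon^{-1/2}\sum_{u\sim v}X_u\Big)+Z_v,\qquad P_v=d_v,$$
where $u\sim v$ denotes adjacency. Orthogonal subspaces would give the rates
$$R_v^*=\tfrac12d_v\ln(1+\rho_v).$$

Let $c_v$ be the number of cliques in $\mathcal Q$ that contain $v$. The *replicated network* has $m_v=c_v/\rho_v^2$ copies of user $v$. Each copy hears every copy of every neighbour, with the gains above. Copies of the same user do not interfere with each other.

### B. Main Results

**Theorem 1.** There is an algorithm that, given a Turing machine and a rational $\Delta>0$, outputs a single-antenna Gaussian IC with rational gains and powers, together with a rational $s$, such that:

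- if the machine halts, then $s_{\rm NE}\ge s+\Delta$;
- if it does not halt, then $s_{\rm cap}\le s$.

**Corollary 1.** No algorithm computes $s_{\rm NE}$ or $s_{\rm cap}$ for all such channels to within any fixed additive constant. Nor can an algorithm list upper bounds that converge to either quantity.

Indeed, either algorithm would let us recognize the machines that do not halt. Thus no formula for $\mathcal C_{\rm NE}$ or $\mathcal C$ that is valid for all $K$ can be evaluated to prescribed accuracy.

The construction rests on a standard low-SNR expansion [16]. For Gaussian inputs with covariances $\Sigma_v$, the loss from interference is proportional to $\operatorname{tr}(\Sigma_u\Sigma_v)$, which favours orthogonality. However, non-Gaussian codes can beat Gaussian ones with the same covariance [17], and a receiver may decode part of the interference. The converse must exclude both escapes.

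### C. Proofs

#### 1) Non-equilibrium points

For a law $\mu$ on $\mathbb R^n$, let $\bar x_\mu$ and $\Sigma_\mu$ be its mean and covariance. Let $M_\mu$ be $\Sigma_\mu$ with all eigenvalues above $1$ replaced by $1$. We write $|\cdot|_F$ for the Frobenius norm.

The first lemma says that, after a little information is revealed, the mean and covariance are insensitive to small changes of measure. It is in the spirit of the decompositions in [18].

**Lemma 2.** Let $X$ have finite support and $E|X|^2\le n$, and let $\kappa>0$. There is a finite-valued $U$ with $I(U;X)\le2n/\kappa$ such that each conditional law $\mu$ of $X$ given $U$ satisfies
$$|M_{\mu'}-M_\mu|_F^2+|\bar x_{\mu'}-\bar x_\mu|^2\le\kappa D(\mu'\|\mu)\quad\text{for all }\mu'\ll\mu.\tag{4}$$

*Proof.* Put $\Psi(\mu)=|I-M_\mu|_F^2+|\bar x_\mu|^2$. Choose $U$ to maximize $E[\Psi(\mu_U)+\kappa H(\mu_U)]$, where $\mu_U$ is the conditional law. A finite-valued maximizer exists by Carathéodory's theorem. Comparison with a constant $U$ gives $\kappa I(U;X)\le E\Psi(\mu_U)\le2n$.

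At each conditional law $\mu$, the function $\Psi+\kappa H$ equals its concave envelope, since otherwise $U$ could be refined. Hence, on the simplex of laws $\mu'\ll\mu$, there is an affine function $\Lambda\ge\Psi+\kappa H$ with equality at $\mu$.

Let $T=I-M_\mu$ and define the affine function
$$\lambda(\mu')=2\operatorname{tr}T-\operatorname{tr}T^2-2E_{\mu'}\langle X-\bar x_\mu,T(X-\bar x_\mu)\rangle+2\langle\bar x_{\mu'},\bar x_\mu\rangle-|\bar x_\mu|^2 .$$
Since $T(I-\Sigma_\mu)=T^2$, we have $\lambda(\mu)=\Psi(\mu)$. Since $T\succeq0$ and $\Sigma_{\mu'}\succeq M_{\mu'}$, the expectation in $\lambda$ is at least $\operatorname{tr}(TM_{\mu'})$. Therefore $\Psi(\mu')-\lambda(\mu')$ is at least the left side of (4).

In particular $\lambda+\kappa H\le\Lambda$, with equality at $\mu$. The point $\mu$ is in the relative interior of the simplex, so $\Lambda$ is the tangent to $\lambda+\kappa H$ there:
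$$\Lambda(\mu')=\lambda(\mu')+\kappa H(\mu')+\kappa D(\mu'\|\mu).$$
The inequality $\Psi+\kappa H\le\Lambda$ now gives (4). ∎

The next lemma bounds the loss from arbitrary interference by an integral of nonnegative terms. It uses the Föllmer martingale representation, as in [19].

**Lemma 3.** Let $X,X'\in\mathbb R^n$ be independent, centered and finitely supported, and let $\rho,\delta>0$. Let $B$ be an independent Brownian motion. Let $\Sigma_t$ be the conditional covariance of $X$ given $(s\sqrt\rho X+B_s)_{s\le t}$. Let $\mu_y$ be the law of $X'$ reweighted by $\exp(\sqrt\delta\langle y,x\rangle-\delta|x|^2/2)$ and normalized. Then
$$E\Sigma_t=\Sigma_0-\rho\int_0^tE\Sigma_s^2\,ds,\tag{5}$$
$$I(X;\sqrt\rho X+Z)=\frac\rho2\operatorname{tr}\Sigma_0-\frac{\rho^2}2\int_0^1(1-t)E\operatorname{tr}\Sigma_t^2\,dt.\tag{6}$$
Moreover, there are random vectors $y_t$ with $E|y_t|^2\le2n+\rho E|X|^2+\delta E|X'|^2$ such that
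$$I(X;\sqrt\rho X+\sqrt\delta X'+Z)\le\frac\rho2\operatorname{tr}\Sigma_0-\rho\delta\int_0^1(1-t)E\operatorname{tr}(\Sigma_t\Sigma_{\mu_{y_t}})\,dt.\tag{7}$$

*Proof.* Let $\hat X_t$ be the conditional mean of $X$ and $\tilde B$ the innovation process, which is a Brownian motion. The filtering equation is $d\hat X_t=\sqrt\rho\,\Sigma_t\,d\tilde B_t$, and it gives (5). Duncan's formula $I(X;\sqrt\rho X+Z)=\frac\rho2\int_0^1E\operatorname{tr}\Sigma_t\,dt$ then gives (6).

Put $N=\sqrt\delta X'+Z$. Its density $p_N$ is the standard Gaussian density times $e^{F}$, where
$$F(y)=\ln E\exp\big(\sqrt\delta\langle y,X'\rangle-\delta|X'|^2/2\big),\qquad\nabla^2F(y)=\delta\Sigma_{\mu_y}\succeq0.$$
The inequality $h(\sqrt\rho X+N)\le-E\ln p_N(\sqrt\rho X+N)$ yields
$$I(X;\sqrt\rho X+N)\le\frac\rho2\operatorname{tr}\Sigma_0-\big[EF(\sqrt\rho X+N)-EF(N)\big].\tag{8}$$

The process $\Xi_t=t\sqrt\rho X+B_t+(1-t)\sqrt\rho\hat X_t$ runs from $0$ to $\sqrt\rho X+B_1$. It satisfies
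$$d\Xi_t=\big(I+(1-t)\rho\Sigma_t\big)\,d\tilde B_t .$$
Let $Z'$ be an independent standard Gaussian vector. Put
$$\Phi(t,x)=EF(x+\sqrt\delta X'+\sqrt{1-t}\,Z').$$
This function solves the backward heat equation, and its first two spatial derivatives are bounded. By Itô's formula, the bracket in (8) equals
$$E\Phi(1,\Xi_1)-\Phi(0,0)=\frac12\int_0^1E\operatorname{tr}\Big[\big((I+(1-t)\rho\Sigma_t)^2-I\big)\nabla^2\Phi(t,\Xi_t)\Big]dt .$$
The first factor in the trace dominates $2(1-t)\rho\Sigma_t$, and the second is positive semidefinite. This gives (7) with $y_t=\Xi_t+\sqrt\delta X'+\sqrt{1-t}\,Z'$. The moment bound follows from $E|\Xi_t|^2\le E|\Xi_1|^2$. ∎

**Lemma 4.** Suppose the machine does not halt and $\epsilon$ is below a threshold computable from the game. Then all admissible inputs of the base network satisfy
$$\sum_vm_v(\iota_v-R_v^*)\le-\epsilon.$$

*Proof.* Put $e_v=(\iota_v-R_v^*)/\rho_v^2$, and suppose that $\sum_vc_ve_v>-\epsilon$. Replacing each input by its conditional mean on a fine finite partition, and using (1), we may assume finite supports. Since $\iota_v\le\rho_vd_v/2$, we have $e_v\le1/4$ for all $v$. Hence also $e_v\ge-C$.

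Apply Lemma 2 to each $X_v$ independently, with $\kappa_v=1/(\epsilon\rho_v^2)$. Let $\Sigma_v$ and $M_v$ be the matrices of the conditional law given $U_v$. Then
$$E\tau(M_v)\le E\tau(\Sigma_v)\le d_v.$$

Fix $v$ and write $\rho=\rho_v$ and $\delta=\rho/\epsilon$. For a neighbour $u<v$, put
$$J_v=I(X_v;\sqrt\rho X_v+Z\mid U_v),\qquad J_{uv}=I(X_v;\sqrt\rho X_v+\sqrt\delta X_u+Z\mid U_u,U_v).$$
Giving receiver $v$ information about other users cannot lower $\iota_v$. Conditioning on $U_v$ costs at most $I(U_v;X_v)\le2\epsilon\rho^2n$. Thus
$$J_v,\ J_{uv}\ \ge\ n\big(R_v^*+(e_v-2\epsilon)\rho^2\big).\tag{9}$$

*Step 1: each user needs enough dimensions.* Let $g(x)=\ln(1+\rho x)-\rho x/(1+\rho)$, so that
$$g'(x)=\frac{\rho^2(1-x)}{(1+\rho x)(1+\rho)}.$$
It follows that $g(1)\ge\rho^2(\frac12-\rho)$, and that $g(x)\le\rho^2(\hat x-\hat x^2/2)$ with $\hat x=\min(x,1)$. Therefore
$$2J_v\le E\ln\det(I+\rho\Sigma_v)\le\rho^2E\operatorname{tr}\big(M_v-\tfrac12M_v^2\big)+\frac{\rho nd_v}{1+\rho}.$$
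Also $2R_v^*=d_vg(1)+\rho d_v/(1+\rho)$. Combining these with (9),
$$E\tau\big(M_v-\tfrac12M_v^2\big)\ge\tfrac12d_v+2e_v-5\epsilon.\tag{10}$$

*Step 2: neighbours are nearly orthogonal.* Let $u<v$ be adjacent, and write $\kappa=\kappa_u$. Given $(U_u,U_v)$, center both inputs and apply Lemma 3 with $X=X_v$ and $X'=X_u$. Expectations below include the average over $(U_u,U_v)$.

By (9), both $J_v$ and $J_{uv}$ are at least $\frac12\rho nd_v-C\rho^2n$. So (6) and (7) give
$$\int_0^1(1-t)E\operatorname{tr}\Sigma_t^2\,dt\le Cn,\qquad\int_0^1(1-t)E\operatorname{tr}(\Sigma_tM_{\mu_{y_t}})\,dt\le C\epsilon n.\tag{11}$$

We next replace $M_{\mu_{y_t}}$ by $M_u$. Let $\mu$ be the centered conditional law of $X_u$, and put $D=D(\mu_y\|\mu)$. Jensen's inequality gives $F(y)\ge-\frac\delta2\operatorname{tr}\Sigma_u$. With (4), this yields
$$D\le\sqrt\delta\,\langle y,\bar x_{\mu_y}\rangle+\tfrac\delta2\operatorname{tr}\Sigma_u\le\sqrt{\delta\kappa D}\,|y|+\tfrac\delta2\operatorname{tr}\Sigma_u.$$
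Hence $D\le\delta\kappa|y|^2+\delta\operatorname{tr}\Sigma_u$.

We have $E|y_t|^2\le4n$. Since $\rho_v\le\rho_u^9$, we also have $\delta\kappa^2\le\epsilon^2$. Using (4) again,
$$E|M_{\mu_{y_t}}-M_u|_F^2\le5\epsilon^2n.$$
By (11) and the Cauchy–Schwarz inequality,
$$\int_0^1(1-t)E\operatorname{tr}(\Sigma_tM_u)\,dt\le C\epsilon n.$$
The matrix $M_u$ is independent of $\Sigma_t$. So by (5) and (11), the left side is at least $\frac12E\operatorname{tr}(\Sigma_vM_u)-C\rho n$. As $\Sigma_v\succeq M_v$ and $\rho\le\epsilon$,
$$E\tau(M_uM_v)\le C\epsilon.\tag{12}$$

*Step 3: the cliques fill the space.* For each $Q\in\mathcal Q$,
$$\Big\|\sum_{v\in Q}M_v-I\Big\|^2=1-2\sum_{v\in Q}E\tau\big(M_v-\tfrac12M_v^2\big)+\sum_{u\ne v\in Q}E\tau(M_uM_v).$$
Sum this over $Q$, and use (10), (12) and $\sum_{v\in Q}d_v=1$. The total is at most
$$-4\sum_vc_ve_v+C\epsilon\le C\epsilon.$$
If $C\epsilon\le\theta_0^2$, then (2) holds. This contradicts Proposition 1(b). ∎

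Now take admissible inputs for the replicated network. Select one copy of each user uniformly at random, and give all unselected inputs to the receivers. What remains is the base network. Apply Lemma 4 and average over the selection. By Lemma 1(a), a machine that does not halt gives
$$s_{\rm cap}\le s^*-\epsilon,\qquad\text{where }s^*=\sum_vm_vR_v^*.\tag{13}$$

#### 2) Achievable Nash equilibria

**Lemma 5.** If the machine halts, the replicated network has $s_{\rm NE}\ge s^*$.

*Proof.* Take the projections of Proposition 1(a). Let the copies of $v$ send independent $\mathcal N(0,\Pi_v)$ vectors, which are admissible.

In the range of $\Pi_v$, the interference at a copy of $v$ is Gaussian. Its average power per dimension is
$$\frac{\rho_v}{\epsilon d_v}\sum_{u\sim v}m_u\tau(\Pi_u\Pi_v),$$
which tends to zero with $\theta$. So this copy obtains at least $R_v^*-o(1)$.

Now let it deviate. Choose $Q\in\mathcal Q$ containing $v$. Give its receiver all the interfering inputs except one copy of each $u\in Q\setminus\{v\}$. The remaining noise is Gaussian with covariance
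$$I+(\rho_v/\epsilon)(I-\Pi_v).$$
Water-filling puts all the power in the range of $\Pi_v$, because the resulting level $1+\rho_v$ is below $1+\rho_v/\epsilon$. So no deviation exceeds $R_v^*$.

The inputs are thus $o(1)$-stable as $\theta\to0$, and Lemma 1(b) applies. ∎

To finish the proof of Theorem 1, take $T$ disjoint copies of the replicated network, with $T\epsilon>\Delta$. Compute a rational $s$ between $T(s^*-\epsilon)$ and $Ts^*-\Delta$. The two claims follow from Lemma 5 and (13). ∎

## V. Weakly Coupled Networks

### A. Main Results

Rescale the inputs so that $h_{ii}=1$. Put
$$\nu_i=1+\sum_{j\ne i}h_{ij}^2P_j,\qquad L_i=\tfrac12\ln(1+P_i/\nu_i).$$
Thus $L_i$ is the rate obtained by treating full-power Gaussian interference as noise.

Call the network *weakly coupled at levels* $\sigma_i\in[1,1+P_i)$ if two conditions hold:

1. $h_{ij}^2(\sigma_j+\nu_j-1)\le\sigma_i$ for all $i\ne j$.
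2. The matrix $A$ with zero diagonal and off-diagonal entries
$$A_{ij}=|h_{ij}|\Big(1+\sqrt{\tfrac{P_i+\nu_i}{P_i+1-\sigma_i}}\Big)$$
has spectral radius less than $1$.

**Theorem 2.**

(a) If the network is weakly coupled with all $\sigma_i=1$, then $\mathcal C_{\rm NE}=\{(L_1,\dots,L_K)\}$.

(b) If $K=2$ and the network is weakly coupled with $\sigma_1=1$ and $\sigma_2=h_{21}^2\nu_1>1$, then
$$\mathcal C_{\rm NE}=\{L_1\}\times\big[L_2,\ \tfrac12\ln(P_2+\nu_2)-L_1\big].$$
This segment lies in $\mathcal C_{\rm NE}$ whenever $1<h_{21}^2\nu_1<1+P_2$, even without weak coupling.

In part (a), condition 1 reads
$$\mathsf{INR}_{ij}\Big(1+\sum_{l\ne j}\mathsf{INR}_{jl}\Big)\le\mathsf{SNR}_j,$$
where $\mathsf{INR}_{ij}=h_{ij}^2P_j$ and $\mathsf{SNR}_j=P_j$. This is a finite-SNR form of the condition in [20], under which treating interference as noise is within a constant gap of capacity. Part (b) shows that the threshold is sharp for two users.

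Berry and Tse obtain a one-point Gaussian region in the noisy-interference regime of [21]. For symmetric channels at high SNR, that regime ends near $\mathsf{INR}=\mathsf{SNR}^{1/3}$, whereas part (a) reaches $\mathsf{SNR}^{1/2}$. Our proof applies the transport method that [12] used for Costa's corner point to all users at once, and closes it with a contraction.

The two theorems together show that the selfish problem can be far easier than the cooperative one.

**Corollary 2.** There is a class of Gaussian ICs on which $\mathcal C_{\rm NE}$ is the single point $(L_1,\dots,L_K)$, while $s_{\rm cap}$ cannot be computed to within any additive constant.

*Proof.* In the networks of Theorem 1, delete every link from $v$ to $u$ with $u<v$. Lemma 4 did not use these links, and deleting them does not lower achievable rates. So $s_{\rm cap}$ remains uncomputable.

After rescaling, every squared cross gain is at most $\epsilon^7$, and every $\nu_i\le1+C\epsilon^6$. The matrix $A$ is strictly triangular. Theorem 2(a) therefore applies when $\epsilon$ is small. ∎

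### B. Proofs

#### 1) Non-equilibrium points

Take $\eta$-stable inputs. Centering them changes no mutual information, so assume they are centered. Write
$$\gamma_s=\mathcal N(0,sI),\qquad s_i=\sigma_i+\nu_i-1,\qquad V_i=\sum_{j\ne i}h_{ij}X_j,$$
and define
$$\alpha_i=n^{-1/2}\,W_2\big(X_i+\sqrt{s_i}Z,\ \gamma_{P_i+s_i}\big),\qquad\beta_i=\sum_{j\ne i}|h_{ij}|\alpha_j.$$

Adding the same independent vector to two random vectors does not increase their $W_2$ distance. By condition 1, replacing $X_j$ by a $\gamma_{P_j}$ vector therefore moves the law of $V_i+\sqrt{\sigma_i}Z$ by at most $|h_{ij}|\alpha_j\sqrt n$. Replacing the interferers one at a time gives
$$W_2\big(V_i+\sqrt{\sigma_i}Z,\ \gamma_{s_i}\big)\le\beta_i\sqrt n.\tag{14}$$

Let $Y_i'$ be the output when user $i$ deviates to $\gamma_{P_i}$. It is distributed as $V_i+\sqrt{\sigma_i}Z$ plus independent Gaussian noise of variance $P_i+1-\sigma_i$. By (14) and the joint convexity of relative entropy,
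$$D(Y_i'\,\|\,\gamma_{P_i+\nu_i})\le\frac{n\beta_i^2}{2(P_i+1-\sigma_i)}.$$

Stability gives $h(Y_i)\ge h(Y_i')-\eta n$, and $E|Y_i|^2\le E|Y_i'|^2$. So the same bound holds for $Y_i$, with $\eta n$ added. Talagrand's inequality $W_2(\mu,\gamma_s)^2\le2sD(\mu\|\gamma_s)$ [22] now yields
$$n^{-1/2}\,W_2(Y_i,\gamma_{P_i+\nu_i})\le\beta_i\sqrt{\tfrac{P_i+\nu_i}{P_i+1-\sigma_i}}+O(\sqrt\eta).\tag{15}$$

Add independent Gaussian noise of variance $\sigma_i-1$ to $Y_i$. By (14), the result is within $\beta_i\sqrt n$ of $X_i+\sqrt{s_i}Z$. The triangle inequality and (15) then give
$$\alpha\le A\alpha+O(\sqrt\eta)$$
coordinatewise. By condition 2, $(I-A)^{-1}$ exists and has nonnegative entries. Hence $\alpha$ and $\beta$ are $O(\sqrt\eta)$, uniformly in $n$.

By (1) and (15), each $h(Y_i)$ is within $O(\sqrt\eta)n$ of its Gaussian value. If $\sigma_i=1$, then (14) shows the same for $h(V_i+Z)$, so $\iota_i=L_i+O(\sqrt\eta)$. This gives the converse in (a), and $R_1=L_1$ in (b).

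In case (b),
$$\iota_2=\tfrac12\ln(P_2+\nu_2)-\tfrac1nI(X_1;h_{21}X_1+Z)+O(\sqrt\eta).$$
The subtracted term is at most $\frac12\ln\nu_2$. Since $h_{21}^2\nu_1>1$, it is at least $\frac1nI(X_1;X_1+\sqrt{\nu_1}Z)$. By (1) and the bound on $\alpha_1$, this last quantity is $L_1-O(\sqrt\eta)$. The converse in (b) follows.

#### 2) Achievable Nash equilibria

White Gaussian inputs are $0$-stable and have rates $L_i$. This completes (a).

For (b), assume $1<h_{21}^2\nu_1<1+P_2$ and take $r\in[L_1,\frac12\ln\nu_2]$. Let $X_2\sim\gamma_{P_2}$. Let $X_1$ be uniform on a typical random Gaussian codebook of rate $r$ that meets the power constraint. The standard random coding estimate gives
$$\tfrac1nI(X_1;X_1+\sqrt sZ)\to\min\{r,\tfrac12\ln(1+P_1/s)\}$$
simultaneously for any finite set of values of $s$.

- Taking $s=\nu_1$ gives $\iota_1\to L_1$, which is the capacity of user 1's channel.
- Taking $s=(1+P_2)/h_{21}^2>\nu_1$ shows that $\frac1nh(Y_2)$ tends to its maximum over admissible inputs. So user 2 also gains only $o(1)$ by deviating.
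- Taking $s=1/h_{21}^2$ gives $\iota_2\to\frac12\ln(P_2+\nu_2)-r$.

As $r$ varies these rates cover the segment, and Lemma 1(b) completes the proof. ∎

## VI. Conclusions

The problem posed in [1] has no computable answer for single-antenna Gaussian networks with arbitrarily many users, and neither has the capacity problem. The hard instances need no elaborate codes. Their good equilibria use Gaussian codebooks and treat interference as noise, and the whole difficulty lies in choosing non-commuting signal subspaces over long blocks. In weakly coupled networks that meet the threshold of Theorem 2(a), arbitrary codes add no equilibrium rates to those of the restricted games in [2], [3].

Theorem 1 uses many users at very low SNR. It does not rule out approximation to within a constant gap *per user*, and it says nothing about any fixed $K$. Whether some fixed number of single-antenna users already gives an uncomputable region remains open. So does the exact two-user equilibrium region when both users exceed the threshold of Theorem 2(a) and the interference is not strong.

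## References

[1] R. A. Berry and D. N. C. Tse, "Shannon meets Nash on the interference channel," *IEEE Trans. Inf. Theory*, 2011. arXiv:1007.1756.

[2] W. Yu, G. Ginis and J. M. Cioffi, "Distributed multiuser power control for digital subscriber lines," *IEEE J. Sel. Areas Commun.*, 2002.

[3] R. Etkin, A. Parekh and D. Tse, "Spectrum sharing for unlicensed bands," *IEEE J. Sel. Areas Commun.*, 2007.

[4] R. Etkin, D. Tse and H. Wang, "Gaussian interference channel capacity to within one bit," *IEEE Trans. Inf. Theory*, 2008.

[5] S. Saha and R. A. Berry, "On information theoretic games for interference networks," *Proc. Asilomar Conf.*, 2010.

[6] C. T. Li, "Undecidability of network coding, conditional information inequalities, and conditional independence implication," *IEEE Trans. Inf. Theory*, 2023.

[7] L. Kühne and G. Yashfe, "On entropic and almost multilinear representability of matroids," arXiv:2206.03465.

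[8] D. Elkouss and D. Pérez-García, "Memory effects can make the transmission capability of a communication channel uncomputable," *Nature Commun.*, 2018.

[9] H. Boche, R. F. Schaefer and H. V. Poor, "Shannon meets Turing: Non-computability and non-approximability of the finite state channel capacity," arXiv:2008.13270.

[10] M. Agarwal, "Non-existence of certain kind of finite-letter mutual information characterization for a class of time-invariant Markoff channels," arXiv:1804.05977.

[11] Z. Ji, A. Natarajan, T. Vidick, J. Wright and H. Yuen, "MIP\* = RE," arXiv:2001.04383.

[12] Y. Polyanskiy and Y. Wu, "Wasserstein continuity of entropy and outer bounds for interference channels," *IEEE Trans. Inf. Theory*, 2016.

[13] L. Mančinska, D. E. Roberson and A. Varvitsiotis, "On deciding the existence of perfect entangled strategies for nonlocal games," *Chicago J. Theor. Comput. Sci.*, 2016.

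[14] L. Mančinska, P. Spaas, T. Spirig and M. Vernooij, "Gap-preserving reductions and RE-completeness of independent set games," arXiv:2505.05253.

[15] I. Goldbring and B. Hart, "The universal theory of the hyperfinite II₁ factor is not computable," arXiv:2006.05629.

[16] S. Verdú, "Spectral efficiency in the wideband regime," *IEEE Trans. Inf. Theory*, 2002.

[17] E. Abbe and L. Zheng, "A coordinate system for Gaussian networks," *IEEE Trans. Inf. Theory*, 2012.

[18] R. Eldan, "Taming correlations through entropy-efficient measure decompositions with applications to mean-field approximation," *Probab. Theory Relat. Fields*, 2020.

[19] R. Eldan and D. Mikulincer, "Stability of the Shannon–Stam inequality via the Föllmer process," *Probab. Theory Relat. Fields*, 2020.

[20] C. Geng, N. Naderializadeh, A. S. Avestimehr and S. A. Jafar, "On the optimality of treating interference as noise," *IEEE Trans. Inf. Theory*, 2015.

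[21] X. Shang, G. Kramer and B. Chen, "A new outer bound and the noisy-interference sum-rate capacity for Gaussian interference channels," *IEEE Trans. Inf. Theory*, 2009. See also the independent papers of Annapureddy–Veeravalli and Motahari–Khandani in the same journal and year.

[22] M. Talagrand, "Transportation cost for Gaussian and other product measures," *Geom. Funct. Anal.*, 1996.
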